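# Ultraviolet Scaling Exponents of an Isolated Bose Gas from Kinetic Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Isolated Bose gases far from equilibrium are expected to approach a non-thermal fixed point without fine-tuning, with exponents that are usually obtained by assuming self-similarity. We derive the ultraviolet exponents of the homogeneous three-dimensional gas without this assumption. For isotropic solutions of the Boltzmann–Nordheim equation at high occupation, we prove that the energy moves to momenta of order $t^{1/4}$ and that the non-condensed fraction is of order $t^{-1/2}$, until both reach the order of their equilibrium values. The bounds are two-sided and their constants are universal. They fix $\alpha=-5/4$ and $\beta=-1/4$, and exclude the four-wave value $\beta=-1/6$ as an asymptotic exponent. For classical waves, the same front law holds for every finite-energy solution whose particles accumulate at zero momentum, even if no condensate ever forms.

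## 1. Introduction

A closed quantum gas can lose memory of its preparation long before it thermalizes. The theory of non-thermal fixed points (NTFPs) describes this stage through the scaling law

$$n(k,t)=(t/t_0)^{\alpha}f\big[(t/t_0)^{\beta}k\big] \tag{1}$$

for the momentum distribution. Madeira and Bagnato [1] reviewed the evidence for Equation (1) in Bose gases. They stressed that it appears for many initial states, and that its exponents may sort far-from-equilibrium systems into universality classes.

One of their examples is the homogeneous gas of Glidden et al. [2], in which particles flow to the infrared (IR) and energy to the ultraviolet (UV). The measured UV exponents are $\alpha=-0.70(7)$ and $\beta=-0.14(2)$. These are compared in [1] with $\alpha/\beta=5$, from energy conservation, and with $\beta=-1/6$, from four-wave turbulence (see also [3]).

However, a condensate mediates three-wave processes, which can change a UV fixed point [4]. The self-similar front that follows condensation goes back to Svistunov (see [5]). For the classical wave kinetic equation, Escobedo and Velázquez [6] derived a three-wave equation heuristically and conjectured that it governs late times. Kierkels and Velázquez [7] constructed self-similar solutions of that reduced equation, with $\beta=-1/4$.

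Less has been proved for the full kinetic equations. In the classical case, the energy is known to escape to infinity [6,8], and its speed has been bounded from above [6]. In the quantum case, a condensate forms in finite time below the critical temperature [9,10]. Cai and Lu [11] constructed solutions that approach equilibrium at a rate close to $t^{-1/152}$, with a temperature-dependent constant. For a different classical model, with an inert condensate, Luo and Liu [12] bounded the non-condensed fraction by a power that decays more slowly than $t^{-1/40}$. We know of no earlier lower bound on the speed of the front, and of no matching bounds for either observable.

Here we prove such bounds, from the quench to the equilibrium scale. The value $-1/4$ was anticipated in the works above. What is new is the proof that solutions must follow it, together with estimates of when they start and stop doing so.

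The scope should be made clear. Our results concern the isotropic kinetic equation with free-particle dispersion and an interacting condensate. We do not derive this equation from many-body dynamics, and we do not address IR coarsening.

Section 2 introduces the model and states the results. Section 3 proves them, following the stages of the evolution. Section 4 gives a summary and returns to the experiment.

## 2. Kinetic Equation and Universal Scaling

Consider bosons of mass $m_a$, scattering length $a$, and density $\rho$. Let $Q^2$ be the conserved mean of $k^2$ per atom. We set $\omega=k^2/Q^2$, measure time in units of $t_Q$, and define

$$\eta=\frac{Q^3}{4\pi^2\rho},\qquad t_Q=\frac{m_aQ^2}{32\pi^3\hbar a^2\rho^2}.$$

Thus $1/\eta$ is a typical initial occupation number. For $F=\eta n$, the Boltzmann–Nordheim equation reads

$$\partial_tF_1=\iint\frac{\min_i\sqrt{\omega_i}}{\sqrt{\omega_1}}\Big[(\eta+F_1+F_2)F_3F_4-(\eta+F_3+F_4)F_1F_2\Big]d\omega_3\,d\omega_4, \tag{2}$$

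where $\omega_2=\omega_3+\omega_4-\omega_1\ge0$. The case $\eta=0$ is the classical wave kinetic equation.

To include a condensate, one replaces $\sqrt\omega F\,d\omega$ by a nonnegative measure $g_t$ on $[0,\infty)$. In our units,

$$\int dg_t=\int\omega\,dg_t=1. \tag{3}$$

A *solution* is a family $g_t$ that satisfies Equation (3) and the time-integrated form of

$$\frac{d}{dt}\int\varphi\,dg=\frac13\iiint\big(A[\varphi]+B[\varphi]\big)\,dg^{\otimes3}+\eta\iint J[\varphi]\,dg^{\otimes2} \tag{4}$$

for all $\varphi\in C^2$ with $\varphi,\varphi',\varphi''$ bounded. In the triple integral, the variables are ordered as $z\le y\le x$. With $h=y-z$ and $w=y+z-x$,

$$A[\varphi]=\frac{\varphi(x+h)+\varphi(x-h)-2\varphi(x)}{\sqrt{xy}},\qquad B[\varphi]=\sqrt{\frac{w}{xyz}}\,\big[\varphi(x)+\varphi(w)-\varphi(y)-\varphi(z)\big].$$

We set $A=0$ if $y=0$, and $B=0$ if $w\le0$. In the double integral, $y\le x$ and

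$$J[\varphi]=\frac12\int_0^{x+y}\kappa\,\big[\varphi(\xi)+\varphi(x+y-\xi)-\varphi(x)-\varphi(y)\big]d\xi,\qquad \kappa=\sqrt{\frac{\min\{x,y,\xi,x+y-\xi\}}{xy}}.$$

Here $\kappa=x^{-1/2}$ if $y=0<x$, and $J=0$ if $x=0$.

Equation (4) is the standard weak form [6,11], after symmetrization. Indeed, the usual cubic kernel is

$$\frac{\min_i\sqrt{\omega_i}}{\sqrt{\omega_1\omega_2\omega_3}}\,(\varphi_3+\varphi_4-\varphi_1-\varphi_2).$$

The choices $\omega_3=z$ and $\omega_3=y$ add up to $A$, and $\omega_3=x$ gives $B$. Global solutions are constructed in [13] for $\eta>0$ and in [6] for $\eta=0$. We do not need uniqueness.

Three elementary facts will be used. First, $A$, $B$, and $J$ vanish on linear functions, which may therefore be added to $\varphi$. Second, $A,B\ge0$ for convex $\varphi$, as in [6,11]. Third,

$$|A|+|B|\le4\|\varphi'\|_\infty,\qquad \frac12\int_0^{x+y}\kappa\,d\xi\le\sqrt x. \tag{5}$$

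The first bound uses $h\le y$, and $x-y\le z$ when $w>0$. The second uses $\kappa\le x^{-1/2}$.

### 2.1. Global Observables

We describe the non-condensed cloud by its moments,

$$M_p(t)=\int_{(0,\infty)}\omega^p\,dg_t.$$

The non-condensed fraction is $m=M_0$. The momentum that carries the energy is $k_{\rm UV}=Q\sqrt{M_2}$. We will compare them with the scale

$$\Omega(t)=\min\{t^{1/2},\eta^{-2/5}\}.$$

The second entry is of the order of the final temperature, and is infinite for $\eta=0$. The Bose–Einstein equilibrium has $m\approx1.64\,\eta^{2/5}$ [11].

The initial state enters through $M_3(0)$ and through

$$\nu=\inf_{0<r\le1}\frac{g_0([0,r])}{r^{3/2}},\qquad \lambda=\max\{\eta,\nu\},\qquad \ell=\ln(e/\lambda).$$

The condition $\lambda>0$ always holds for a quantum gas. For classical waves, it holds if the initial spectrum is bounded below near $k=0$ or contains a condensate.

Below, $C$ denotes a universal constant that may change from line to line. The symbol $\asymp$ means equality up to universal factors.

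### 2.2. Scaling Laws

**Theorem 1.** *There is a universal $\eta_0>0$ such that every solution with $0\le\eta\le\eta_0$ and $\lambda>0$ satisfies*

$$m(t)\le C/\Omega(t)\quad\text{for } t\ge C\ell^2, \tag{6}$$

$$M_3(t)\le M_3(0)+C\,\Omega(t)^2\quad\text{for } t\ge0. \tag{7}$$

*Whenever $t\ge C\ell^2$ and $\Omega(t)^2\ge M_3(0)$, it follows that*

$$M_p(t)\asymp\Omega(t)^{p-1}\quad(0\le p\le3), \tag{8}$$

*and, for $0<b<1$, the energy outside $[b\Omega,\Omega/b]$ is at most $Cb$.*

Since $\ell\le\ln(e/\eta)$, every initial state with a given bound on $M_3(0)$ has a scaling window that contains

$$\ln^2(1/\eta)\ll t\le\eta^{-4/5}$$

when $\eta$ is small. For the box-shaped initial distribution discussed in [1], $\nu=(3/5)^{3/2}$, so the window opens at a time of order one.

Some classical solutions accumulate near $\omega=0$ without ever forming a condensate [6]. The next result includes them, and it needs no moment beyond the energy.

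**Theorem 2.** *Let $\eta=0$, and suppose that $g_t\to\delta_0$ weakly as $t\to\infty$. Then, for $0<b<1$,*

$$\limsup_{t\to\infty}\int_{\omega\le b\sqrt t}\omega\,dg_t\le100\sqrt b,\qquad \limsup_{t\to\infty}\int_{\omega\ge\sqrt t/b}\omega\,dg_t\le24b^2.$$

By Theorem 3.2 of [6], the hypothesis holds unless $g_0$ is supported on a discrete lattice. The second inequality is of the type already obtained in [6]; the first is new.

Both theorems place almost all the energy at $k\asymp t^{1/4}$. Suppose that a component of the form (1) carries a fixed fraction of the energy, over a range of times whose ratio tends to infinity within the window. Its location forces $\beta=-1/4$, and its energy forces $\alpha=5\beta$. Hence

$$\alpha=-\tfrac54,\qquad\beta=-\tfrac14. \tag{9}$$

## 3. Stages of the Evolution

### 3.1. Transfer out of a Shell

We monitor the low-energy population and the population of a shell through

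$$L_R(t)=\int e^{-\omega/R}dg_t,\qquad q_\mu(t)=g_t\big((\mu/2,\mu]\big).$$

The following lemma is a variant of the one-scale estimate of Luo and Liu [10]. The use of its logarithm in Section 3.2 is also their idea.

**Lemma 1.** *Let $\mu>0$, let $N\ge2$ be an integer, and put $R=\mu/(2N)$. Then*

$$\dot L_R+4\eta\sqrt m\,L_R\ \ge\ \frac{q_\mu^2}{8N\mu}\int_{[0,\mu/4]}e^{-\omega/R}dg. \tag{10}$$

*Moreover, if $\eta\le1/5$, then for all $0<R\le1$,*

$$L_R(1)\ge\lambda R^{3/2}/400. \tag{11}$$

*Proof.* Take $\varphi=e^{-\omega/R}$. By Equation (5), the negative part of the bracket in $J$ contributes at most $2\varphi(y)\sqrt x$ in absolute value. Its double integral is at most $4L_RM_{1/2}$, and $M_{1/2}\le\sqrt m$ by the Cauchy–Schwarz inequality.

The cubic integrand is nonnegative. We keep only triples with one entry $z\le\mu/4$ and two entries in the shell. The three possible positions of $z$ cancel the factor $1/3$. On these triples $h\ge R$, so

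$$A=\frac{e^{-z/R}\,e^{-(x-y)/R}\,(1-e^{-h/R})^2}{\sqrt{xy}}\ge\frac{(1-e^{-1})^2}{\mu}\,e^{-z/R}e^{-(x-y)/R}.$$

Divide the shell into $N$ cells of length $R$. By Cauchy–Schwarz, the pairs that share a cell have measure at least $q_\mu^2/N$. For those pairs, $e^{-(x-y)/R}\ge e^{-1}$. Since $(1-e^{-1})^2/e>1/8$, Equation (10) follows.

For Equation (11), we also keep the gain term of $J$. If $x,y\in[R,2]$ and $\xi\le R$, then $\kappa\ge\sqrt\xi/2$. Such a pair gains at least $R^{3/2}/(3e)$.

Equation (3) gives $g([0,2])\ge1/2$. Hence either $g([R,2])\ge1/4$, and the integrated gain is at least $R^{3/2}/(48e)$, or $L_R\ge1/(4e)$. In both cases,

$$\dot L_R\ge\eta\Big(\frac{R^{3/2}}{48e}-5L_R\Big).$$

Integrating over $[0,1]$, with $L_R(0)\ge\nu R^{3/2}/e$, proves Equation (11). ∎

As $R\to0$, $L_R$ tends to $1-m$. Dropping the right-hand side of Equation (10) therefore gives

$$m(t)\le m(s)+4\eta\int_s^t\sqrt{m(t')}\,dt'\qquad(s\le t). \tag{12}$$

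### 3.2. Formation of the Condensate

The first stage converts the small population in Equation (11) into a macroscopic condensate.

**Lemma 2.** *If $\eta\le\eta_0$ and $\lambda>0$, there is a time $s_0\le C\ell^2$ with $m(s_0)\le1/4$.*

*Proof.* Let $\mu_j=16\cdot2^{-j}$ for $j\ge0$. By Equation (11), we can choose integers $N_j$ with $8\le N_j\le C(\ell+j)$ such that

$$L_{R_j}(1)\ge2e\cdot e^{-N_j/2},\qquad R_j=\frac{\mu_j}{2N_j}\le1.$$

Consider $I=[1,1+\tau]$, where $4\eta\tau\le1$. Equation (10) implies $L_{R_j}\ge2e^{-N_j/2}$ throughout $I$.

Frequencies above $\mu_j/4$ contribute at most $e^{-N_j/2}$ to $L_{R_j}$. The integral in Equation (10) is thus at least $L_{R_j}/2$, and

$$\frac{d}{dt}\ln L_{R_j}+4\eta\ge\frac{q_{\mu_j}^2}{16N_j\mu_j}.$$

Since $L_{R_j}\le1$, integration gives $\int_Iq_{\mu_j}^2\,dt\le8N_j^2\mu_j$. The shells cover $(0,16]$, so Minkowski's inequality yields

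$$\big\|g_t((0,16])\big\|_{L^2(I)}\le\sum_{j\ge0}N_j\sqrt{8\mu_j}\le C_1\ell,$$

with $C_1$ universal.

Choose $\tau=64C_1^2\ell^2$. The condition $4\eta\tau\le1$ holds for small $\eta_0$, because $\ell\le\ln(e/\eta)$. At some time $s_0\in I$, the population of $(0,16]$ is at most $1/8$. By Equation (3), the population above $16$ is at most $1/16$. ∎

### 3.3. Draining of the Cloud

Once the condensate holds most atoms, it drains every shell of the cloud. Energy conservation limits how many atoms can avoid this by moving to high frequencies. Together, these facts give the sharp rate.

Put $\delta_\eta=(2^{22}\eta)^{2/5}$, and take $\eta_0$ small enough that $\delta_\eta\le1/4$.

**Lemma 3.** *Let $0<\delta\le1/4$, $\delta\ge\delta_\eta$, and $\tau=2^{16}/\delta^2$. If $m(s)\le\delta$, then $m\le2\delta$ on $I=[s,s+\tau]$, and $m(s+\tau)\le\delta/2$.*

*Proof.* The assumption $\delta\ge\delta_\eta$ ensures that

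$$4\eta\tau\sqrt{2\delta}\le\delta/8. \tag{13}$$

Let $\bar m=\sup_Im$. Equations (12) and (13) give

$$\bar m\le\delta+\frac\delta8\sqrt{\frac{\bar m}{2\delta}}.$$

If $\bar m>2\delta$, this implies $\bar m\le\delta+\bar m/16$, a contradiction. Thus $m\le2\delta\le1/2$ on $I$.

Now apply Equation (10) with $N=2$. The condensate alone makes the integral on the right at least $1/2$. Also, $L_R(s)\ge1-\delta$ and $L_R\le1$. Therefore, for every $\mu>0$,

$$\int_Iq_\mu^2\,dt\le32\mu\Big(\delta+\frac\delta8\Big)=36\mu\delta.$$

Summing over the shells $\mu=(8/\delta)2^{-j}$, $j\ge0$, we obtain

$$\big\|g_t((0,8/\delta])\big\|_{L^2(I)}\le\frac{6\sqrt8}{1-2^{-1/2}}<64.$$

At some time $s'\in I$, this population is at most $64/\sqrt\tau=\delta/4$. The population above $8/\delta$ is at most $\delta/8$, by Equation (3). Hence $m(s')\le3\delta/8$. Equations (12) and (13) then give $m(s+\tau)\le\delta/2$. ∎

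*Proof of Equation (6).* Starting from the time $s_0$ of Lemma 2, define

$$\delta_i=\max\{2^{-i-2},\delta_\eta\},\qquad s_{i+1}=s_i+2^{16}/\delta_i^2.$$

By induction, $m(s_i)\le\delta_i$, and $m\le2\delta_i$ on $[s_i,s_{i+1}]$. These intervals cover $[s_0,\infty)$.

If $\delta_i>\delta_\eta$, summing a geometric series gives $s_{i+1}-s_0\le\frac43\,2^{16}/\delta_i^2$. Consequently,

$$m(t)\le C\max\{(t-s_0)^{-1/2},\eta^{2/5}\}.$$

For $t\ge2s_0$, this is Equation (6). ∎

### 3.4. Speed of the Front and Saturation

The opposite bound comes from the third moment. The quantum term is treated by an inequality of Povzner type, familiar from the classical Boltzmann equation.

We approximate $\omega^3$ from below by

$$\chi_\Lambda(\omega)=\frac{\omega^3}{(1+\omega/\Lambda)^2},\qquad 0\le\chi_\Lambda''=\frac{6\omega}{(1+\omega/\Lambda)^4}\le6\omega.$$

This function is admissible, since it differs from $\Lambda^2\omega$ by a bounded function with bounded derivatives.

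The brackets in $A$ and $B$ are integrals of $\chi_\Lambda''$ against nonnegative weights. They are therefore bounded by their values for $\omega^3$, which are $6xh^2$ and $3(y+z)(x-y)(x-z)$.

When $w>0$, we have $w\le z$, $x-y\le z$, and $x-z\le y$. With $\theta=z/y$, it follows that

$$A+B\le6xy\big[(1-\theta)^2+\theta\big]\le6xy.$$

Since $xy\le\omega_1\omega_2+\omega_2\omega_3+\omega_3\omega_1$, Equation (3) gives

$$\frac13\iiint\big(A[\chi_\Lambda]+B[\chi_\Lambda]\big)\,dg^{\otimes3}\le6. \tag{14}$$

*Proof of Equation (7).* We may assume $M_3(0)<\infty$. We first check that $M_3$ remains finite.

By convexity, the bracket in $J[\chi_\Lambda]$ is at most

$$\chi_\Lambda(x+y)-\chi_\Lambda(x)\le y\,\chi_\Lambda'(x+y)\le12\,y\,\chi_\Lambda(x)/x.$$

Using Equation (5), we find

$$J[\chi_\Lambda]\le12\,y\,\chi_\Lambda(x)/\sqrt x\le12\,y\,\big(\chi_\Lambda(x)+x\big). \tag{15}$$

Thus $X=\int\chi_\Lambda\,dg$ obeys $\dot X\le6+24\eta(X+1)$. Gronwall's inequality and the limit $\Lambda\to\infty$ show that $M_3$ is locally bounded.

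Next, put $S=x+y$. The bracket in $J[\omega^3]$ equals $3S[xy-\xi(S-\xi)]$. For $\xi\in[S/4,3S/4]$, we have $\kappa\ge(2x)^{-1/2}$ and $\xi(S-\xi)\ge3S^2/16$. Hence

$$J[\omega^3]\le6x^{5/2}y-\frac{9S^4}{64\sqrt{2x}}\le6x^{5/2}y-\frac{x^{7/2}}{11}.$$

Jensen's inequality for the probability measure $\omega\,dg$ gives $M_{5/2}\le M_3^{3/4}$ and $M_{7/2}\ge M_3^{5/4}$. Therefore

$$\iint J[\omega^3]\,dg^{\otimes2}\le12M_3^{3/4}-\frac{M_3^{5/4}}{11}\le C-\frac{M_3^{5/4}}{22}.$$

By Equation (15), $J[\chi_\Lambda]$ is bounded above by the integrable function $12x^{5/2}y$. Fatou's lemma allows us to let $\Lambda\to\infty$ in Equation (4). For small $\eta_0$, we obtain

$$M_3(t)\le M_3(s)+\int_s^t\Big(7-\frac{\eta}{22}M_3^{5/4}\Big)dt'. \tag{16}$$

In particular, $M_3(t)\le M_3(0)+7t$.

For $\eta>0$, let $D=\max\{M_3(0),(154/\eta)^{4/5}\}$, and suppose that $M_3(t)>D$. The function $M_3$ is lower semicontinuous, being a supremum of continuous functions. There is thus a last time $s<t$ at which $M_3(s)\le D$. The integrand in Equation (16) is negative on $(s,t]$, which is a contradiction.

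Hence $M_3\le D$ at all times. The two bounds together give Equation (7). ∎

*Completion of Theorem 1.* At the stated times, $m\le C/\Omega$ and $M_3\le C\Omega^2$. The energy below $b\Omega$ is at most $b\Omega m\le Cb$. The energy above $\Omega/b$ is at most $b^2M_3/\Omega^2\le Cb^2$.

For a small universal $b$, half the energy therefore lies in $[b\Omega,\Omega/b]$. This gives the lower bounds in Equation (8). The upper bounds follow from Hölder's inequality: $M_p\le m^{1-p}$ for $p\le1$, and $M_p\le M_3^{(p-1)/2}$ for $1\le p\le3$. ∎

### 3.5. Classical Waves without a Condensate

For the energy front, a population close to $\omega=0$ is as effective as a condensate.

*Proof of Theorem 2.* Fix $r>0$, and choose $t_r$ such that $g_t([0,r])\ge1/2$ for $t\ge t_r$.

For $\mu\ge4r$, Equation (10) with $N=2$ gives $\dot L_{\mu/4}\ge q_\mu^2/(32e\mu)$ after $t_r$. Equation (3) gives $1-L_R\le1/R$. Therefore

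$$\int_{t_r}^\infty q_\mu^2\,dt\le128e<400.$$

A shell holds energy at most $\mu q_\mu$. Summing over $\mu=2^{-j}\Lambda\ge4r$, we see that the energy in $(4r,\Lambda]$ has $L^2(t_r,\infty)$ norm at most $40\Lambda$. For $t\ge2t_r$, this energy is thus at most $57\Lambda/\sqrt t$ at some time $s\in[t/2,t]$.

The quantity $H_R=R(1-L_R)$ is nonincreasing in time. Its integrand, $R(1-e^{-\omega/R})$, is at most $\min\{\omega,R\}$. Hence

$$H_R(t)\le H_R(s)\le4r+\frac{57\Lambda}{\sqrt t}+\frac R\Lambda.$$

The choices $R=b\sqrt t$ and $\Lambda=\sqrt{bt}$ give $H_R(t)\le4r+58\sqrt b$. The energy below $R$ is at most $H_R/(1-e^{-1})$. Letting $t\to\infty$, and then $r\to0$, proves the first inequality.

For the second, note that $\chi_\Lambda\ge\Lambda^2\omega/4$ when $\omega\ge\Lambda$. Equation (14) then gives

$$\int_{\omega\ge\Lambda}\omega\,dg_t\le\frac4{\Lambda^2}\int\chi_\Lambda\,dg_0+\frac{24t}{\Lambda^2}.$$

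Take $\Lambda=\sqrt t/b$. The first term tends to zero by dominated convergence, since $\chi_\Lambda/\Lambda^2\le\omega$. ∎

### 3.6. The Three-Wave Limit

Theorem 1 also justifies the reduction proposed in [6]. Consider a sequence of solutions $g^n$ as in that theorem, and scales $\sigma_n\to\infty$ inside their windows:

$$\frac{\ell_n^2+M_3^n(0)}{\sigma_n^2}\to0,\qquad\eta_n\sigma_n^{5/2}\to0.$$

The rescaled clouds $G^n_\tau$ are the measures on $(0,\infty)$ defined by

$$\int\varphi\,dG^n_\tau=\sigma_n\int_{(0,\infty)}\varphi(\omega/\sigma_n)\,dg^n_{\sigma_n^2\tau}.$$

**Corollary 1.** *A subsequence converges vaguely on $(0,\infty)$, for every $\tau>0$, to measures $G_\tau$ with unit energy and moments $\asymp\tau^{(p-1)/2}$, $0\le p\le3$. For $\varphi\in C_c^2([0,\infty))$ with $\varphi(0)=0$, the limit satisfies*

$$\frac d{d\tau}\int\varphi\,dG=\iint\frac{\varphi(x+y)+\varphi(x-y)-2\varphi(x)}{\sqrt{xy}}\,dG^{\otimes2}, \tag{17}$$

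*where $x$ is the larger variable and $y$ the smaller.*

*Proof.* On a compact interval of positive $\tau$, Theorem 1 gives $m=O(\sigma_n^{-1})$, and it bounds the mass and third moment of $G^n_\tau$.

Insert $\varphi(\cdot/\sigma_n)$ into Equation (4) and multiply by $\sigma_n^3$. Triples with exactly one zero entry give $1-m$ times the right-hand side of Equation (17), evaluated at $G^n$. Triples with two or three zero entries give nothing. By Equation (5), the remaining triples contribute $O(\sigma_n^2m^3)=O(\sigma_n^{-1})$. The quantum term contributes $O(\eta_n\sigma_n^3\sqrt m)=O(\eta_n\sigma_n^{5/2})$.

The time derivatives are thus bounded, and the Arzelà–Ascoli theorem provides a convergent subsequence. The kernel in Equation (17) is continuous and bounded, and its modulus is at most $\|\varphi''\|_\infty\,y$. Mass escaping toward zero therefore does not contribute, while the mass above $\Lambda$ is at most $1/\Lambda$. This allows us to pass to the limit.

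The localization of energy in Theorem 1 preserves the unit energy and the lower moment bounds. Fatou's lemma preserves the upper bounds. ∎

Up to the unit of time, Equation (17) is the equation studied in [7].

## 4. Final Remarks

We have shown that the UV scaling of a highly occupied Bose gas follows from the kinetic equation, with no assumption of self-similarity and no tuning of the initial state. Table 1 collects the results.

**Table 1.** Stages of the evolution for $\eta\le\eta_0$ and $M_3(0)\le\eta^{-4/5}$. The last two rows hold up to universal factors.

| Stage | Time, in units of $t_Q$ | Non-condensed fraction | $k_{\rm UV}/Q$ |
|---|---|---|---|
| Condensation | at most $C\ell^2$ | reaches $1/4$ or less | |
| Scaling | from $C\ell^2+M_3(0)$ to $\eta^{-4/5}$ | $t^{-1/2}$ | $t^{1/4}$ |
| Saturation | after $\eta^{-4/5}$ | $\eta^{2/5}$ | $\eta^{-1/5}$ |

The decay of the cloud agrees with the law $t^{\alpha-3\beta}$ quoted in [1], evaluated with Equation (9). In physical units, the front in the scaling window is at

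$$k_{\rm UV}\asymp\left(\frac{\hbar a^2\rho^2Q^2\,t}{m_a}\right)^{1/4}.$$

An exponent extracted from $k_{\rm UV}$ at two times $t_1<t_2$ in this window satisfies

$$\left|\beta_{\rm eff}+\tfrac14\right|\le\frac{C}{\ln(t_2/t_1)}.$$

The value $-1/6$ can therefore describe the front only over a bounded ratio of times, whereas the window grows without bound as $\eta\to0$.

This does not contradict the measurement in [2]. Our constants are far from optimal, and that experiment is not in the regime $\eta\le\eta_0$. The results instead predict that deeper quenches, followed for longer times, should give $\beta$ closer to $-1/4$, as long as the kinetic description applies.

We have not proved convergence to a unique scaling function $f$. By Corollary 1, this would follow if Equation (17) had only one unit-energy solution with the stated moment bounds. That question remains open, but the exponents do not depend on its answer.
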